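\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{enumitem}
\setlist[enumerate]{label=\roman*)}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\coker}{coker}
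\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Counting smooth determinantal curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting probability that the determinant of a large random matrix of linear forms in three variables, over a fixed finite field, defines a smooth curve. It is an infinite product of zeta values, and it differs from the constant in Poonen's Bertini theorem. The proof rests on a comparison theorem: a property which is very rare among all forms is also rare among determinants. We also treat large random matrices over $\Fq[t]$ with entries of bounded degree. Their characteristic polynomial has full Galois group with probability tending to one, and for odd $q$ it has squarefree discriminant with an explicit positive limiting probability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

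\subsection{}
Let $\Fq$ be a finite field of characteristic $p$, and let $A_0,A_1,A_2$ be independent, uniformly random $n\times n$ matrices over $\Fq$. The determinant of
$$M=x_0A_0+x_1A_1+x_2A_2$$
is a ternary form of degree $n$, and its zero scheme $C\subset\bP^2$ is called a \textit{determinantal curve}. We ask for the probability that $C$ is a smooth curve, when $q$ is fixed and $n$ tends to infinity.

For two matrices in place of three, such questions are classical. There is an exact formula for the number of matrices with a given characteristic polynomial \cite{Reiner}. Fulman \cite{Fulman} and Wall \cite{Wall} found the limiting probability that this polynomial is squarefree. Hansen and Schmutz \cite{HS} showed that its large irreducible factors behave like those of a uniformly random polynomial (see also \cite{FG}).

For three matrices there is no comparable formula. The determinantal representations of a smooth plane curve of genus $g$ correspond to the line bundles of degree $g-1$ without sections \cite{Beauville}, so their number depends on the arithmetic of the Jacobian and of its theta divisor. By Poonen's Bertini theorem \cite{Poonen}, a \textit{uniformly} random plane curve of large degree is smooth with probability tending to $\zeta_{\bP^2}(3)^{-1}$. Determinants are not uniformly distributed: for instance, they tend to have more rational zeros \cite{BS}. As far as we know, even the existence of the limit has been open for determinantal curves.

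Similar questions arise for matrices over global rings. Eberhard \cite{Eberhard} proved that the characteristic polynomial of a large random integer matrix is irreducible with high probability, as conjectured by Babai and by Vu and Wood, and that its Galois group contains the alternating group. He assumes either the extended Riemann hypothesis or a special distribution of the entries. Wang and Yu \cite{WY} conjectured that a positive proportion of symmetric integer matrices have squarefree discriminant; see \cite{LVW} for conjectural frequencies of conditions of this kind. Over $\Fq[t]$, the Galois group of a random polynomial with independent coefficients of bounded degree was determined in \cite{EP,Entin}.

In this paper we compute the limit for determinantal curves, and we answer the corresponding questions for uniformly random matrices over $\Fq[t]$. Recall that $\zeta_{\bP^2}(i)^{-1}=(1-q^{-i})(1-q^{1-i})(1-q^{2-i})$.

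\begin{theorem}[see Theorem~\ref{T:smooth}]\label{T:A}
For every finite field $\Fq$,
$$\Prob(C\text{ is a smooth curve})=\zeta_{\bP^2}(4)^{-1}\prod_{i\ge3}\zeta_{\bP^2}(i)^{-1}+O\big(q^{-n^{1/7}}\big).$$
\end{theorem}

For $q=2$ the limit is $0.0790\ldots$, whereas Poonen's constant is $21/64$. Theorem~\ref{T:A} also gives the average number of determinantal representations of a smooth plane curve (Corollary~\ref{C:average}).

\begin{theorem}[see Section~\ref{S:char}]\label{T:B}
Fix $d\ge1$. Let $A$ be an $n\times n$ matrix whose entries are independent and uniform among the polynomials of degree at most $d$ in $\Fq[t]$, and put $\chi_A=\det(x-A)$. Then, as $n\to\infty$,
\begin{enumerate}
\item with probability tending to $1$, the polynomial $\chi_A$ is irreducible and separable, with Galois group $\mathfrak S_n$ over both $\Fq(t)$ and $\Fbar(t)$;
\item the ring $\Fq[t][x]/(\chi_A)$ is a Dedekind domain with probability tending to
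$$(1-q^{-2})\prod_{i\ge1}(1-q^{-i});$$
\item if $q$ is odd, the discriminant of $\chi_A$ is squarefree with probability tending to
$$\prod_{\pi}\Big(\big(1+|\pi|^{-1}-|\pi|^{-2}\big)\prod_{i\ge1}\big(1-|\pi|^{-i}\big)\Big)>0,$$
where $\pi$ runs over the primes of $\Fq[t]$ and $|\pi|=q^{\deg\pi}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Our proofs use the uniform distribution of the entries in an essential way. They do not cover symmetric matrices, integer matrices, or determinantal hypersurfaces of higher dimension.
\end{remark}

The constants come from the points of small degree. At such a point the cokernel of $M$ behaves like that of a Haar-random matrix over the completed local ring, as in the model of Friedman and Washington \cite{FW}. We prove what we need of this by counting surjections, following Wood \cite{Wood}.

The difficulty lies in the points of large degree. A singular point of $C$ may have degree of order $n^2$, which is far beyond the range of any direct estimate. Poonen disposes of such points by adding random $p$-th powers to the equation, and this operation has no evident counterpart for $M$. We get around this with the following result, in which $R_n$ denotes the space of ternary forms of degree $n$.

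\begin{theorem}[see Theorem~\ref{T:comp}]\label{T:C}
There is a constant $\gamma>0$ such that, for every subset $B\subset R_n$ and every integer $1\le K\le\sqrt n$,
$$\Prob(\det M\in B)\ll n^{6K}\frac{|B|}{|R_n|}+n^{96}e^{-\gamma K}.$$
\end{theorem}

To prove it we delete a row of $M$. The maximal minors of the remaining rows usually cut out a finite subscheme $Z\subset C$ of degree $m=\binom n2$. This construction is classical, and the Hilbert--Burch theorem shows that $(Z,\det M)$ determines $M$ up to changes of bases. It follows that the density of $\det M$ at a form $f$, relative to the uniform measure, is essentially at most $q^{-m}$ times the number of subschemes of degree $m$ on the curve $f=0$. This quantity can be large. However, a typical $Z$ has few closed points, and no curve of degree $n$ contains many subschemes of that kind. The same device is used in number theory, after Hardy--Ramanujan and Erd\H os, when one discards the integers with too many prime factors.

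The argument works equally well on the Veronese surface and on rational normal scrolls and cones. Since the cones are needed for Theorem~\ref{T:B}, we treat all these surfaces together.

\subsection{Notation}
For a closed point $P$ of a scheme of finite type over $\Fq$ we write $\cO_P$, $\fm_P$ and $\kappa(P)$ for the local ring, its maximal ideal and its residue field. We put $|P|=q^{\deg P}$ and
$$\zeta_U(i)=\prod_{P\in U}(1-|P|^{-i})^{-1},\qquad \eta(Q)=\prod_{i\ge1}(1-Q^{-i}).$$
Note that $\eta(Q)>1/4$ for $Q\ge2$. The \textit{degree} of a sheaf $T$ of finite length is $\dim_{\Fq}H^0(T)$, and the degree of a finite scheme is that of its structure sheaf. We denote by $\Sur(F,T)$ the number of surjections $F\to T$. Implied constants may depend on $q$ and on the surface under consideration, but never on $n$. We assume throughout that $n$ is large.

\section{Matrices of linear forms}\label{S:local}

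\subsection{Definitions}\label{S:def}
Let $\Delta$ be either the triangle with vertices $(0,0),(2,0),(0,2)$, or the convex hull $\Delta_{a,b}$ of $(0,0),(b,0),(0,1),(a,1)$, where $0\le a\le b$ and $b\ge1$. Let $Y$ be the toric surface over $\Fq$ attached to $\Delta$, with its very ample line bundle $\cO(1)$. Let $\delta$ be its degree, which is $4$ or $a+b$ respectively.

Thus $\Delta_{0,1}$ gives $\bP^2$ with the usual $\cO(1)$. The surface is smooth unless $a=0$ and $b\ge2$, in which case it is a cone with one singular point. We write $Y^\circ$ for the smooth locus, and we put $R_j=H^0(Y,\cO(j))$.

We use the following standard facts, see \cite[Ch.~9]{CLS}. For $j\ge0$ the sheaf $\cO(j)$ has no higher cohomology, and the lattice points of $j\Delta$ give a basis of $R_j$. Since $\Delta$ has no interior lattice point,
\begin{equation}\label{E:coh}
H^*(Y,\cO(-1))=0,\qquad r_j:=\dim R_j=\delta\binom{j+1}2+j+1 .
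\end{equation}
The smooth vertices of $\Delta$ give a cover of $Y^\circ$ by at most four affine planes, which we call the \textit{charts}. In each chart, $R_n$ is a space of polynomials of degree at most $\delta n$ which contains all polynomials of degree at most $n$. In particular, for $0\ne f\in R_n$,
\begin{equation}\label{E:points}
\#\{P\in Y^\circ:\deg P=e\}\le \frac{4q^{2e}}e,\qquad
\#\{P\in Y^\circ:\deg P=e,\ f(P)=0\}\le4\delta nq^e .
\end{equation}

From now on $M$ is a uniformly random $n\times n$ matrix with entries in $R_1$. We put
$$f_M=\det M\in R_n,\qquad F=\coker\big(M:\cO(-1)^n\to\cO^n\big).$$
For a closed point $P$, let $c(P)$ be the corank of $M$ at $P$. We regard $f_M$ as an element of $\cO_P$, defined up to a unit. Row and column operations over $\cO_P$ show that $F_P\simeq\cO_P/(f_M)$ if $c(P)\le1$, and that $f_M\in\fm_P^2$ if $c(P)\ge2$.

\subsection{Moments of the cokernel}

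\begin{lemma}\label{L:grow}
We have $\dim R_1U>\dim U$ in each of the following cases:
\begin{enumerate}
\item $T$ is a sheaf of finite length on $Y$, and $U\subsetneq H^0(T)$ is an $\Fq$-subspace which generates $T$;
\item $\xi$ is a non-closed point of $Y$, and $U\ne0$ is a finite-dimensional $\Fq$-subspace of $\kappa(\xi)$.
\end{enumerate}
Here $R_1U$ is the span of the products, taken in $H^0(T(1))$ or in $\cO(1)\otimes\kappa(\xi)$ respectively.
\end{lemma}
\begin{proof}
In case i), extend scalars to $\Fbar$ and choose a linear form $\lambda_0$ which vanishes nowhere on the support of $T$. Then $R_1U\supset\lambda_0U\simeq U$. If equality holds, $U$ is stable under all the ratios $\lambda/\lambda_0$ of linear forms. These ratios generate the coordinate ring of the affine open set $\{\lambda_0\ne0\}$. So $U$ is a proper submodule, and it cannot generate $T$.

In case ii), choose $\lambda,\lambda_0\in R_1$ such that $\lambda/\lambda_0\in\kappa(\xi)$ is defined and transcendental over $\Fq$. Then $U$ is not stable under multiplication by this element.
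\end{proof}

\begin{proposition}\label{P:mom}
For a sheaf $T$ of finite length and of degree $h$, we have $|\bE\Sur(F,T)-1|\le q^{h^2-n}$.
\end{proposition}
\begin{proof}
A surjection $F\to T$ is a row vector $\varphi\in H^0(T)^n$ whose entries generate $T$ and which satisfies $\varphi M=0$. Fix $\varphi$, and let $U$ be the $\Fq$-span of its entries. The entries of $\varphi M$ are independent and uniform in $R_1U$, so $\varphi M=0$ has probability $q^{-n\dim R_1U}$.

The total contribution of the vectors with $U=H^0(T)$ is thus the probability that $n$ random vectors span $\Fq^h$. It lies between $1-q^{h-n}$ and $1$. By Lemma~\ref{L:grow}, each of the at most $q^{h^2}$ other generating subspaces $U$ contributes at most $q^{n\dim U}q^{-n(\dim U+1)}=q^{-n}$.
\end{proof}

\begin{corollary}\label{C:medium}
The following hold:
\begin{enumerate}
\item If $2\deg P\le\sqrt n$ then $\Prob(c(P)\ge2)\le6|P|^{-4}$.
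\item Let $W\subset Y$ be a finite subscheme of degree $h\le\sqrt n$, supported on at most two points. The probability that $f_M$ vanishes on $W$ and that $c(P)\le1$ for all $P\in W$ is at most $8q^{-h}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The group $\Aut T$ acts freely on the surjections $F\to T$. Hence, if $T$ has degree at most $\sqrt n$, it is a quotient of $F$ with probability at most $2/|\Aut T|$. Apply this to $T=\kappa(P)^2$ and to $T=\cO_W$.
\end{proof}

\subsection{Local statistics}
Let $P$ be a closed point, put $Q=|P|$, and let $I\subset\cO_P$ be an ideal of finite colength. We define an event $E(I)$ and a number $\mu(I)$ by
\begin{align*}
E(I)&=\{c(P)=0\}, & \mu(I)&=\eta(Q) && \text{if } I=\cO_P,\\
E(I)&=\{c(P)=1,\ f_M\in I\}, & \mu(I)&=\frac{\eta(Q)}{(1-Q^{-1})^2\,|\cO_P/I|} && \text{if } I\subset\fm_P.
\end{align*}

\begin{proposition}\label{P:local}
Let $P_1,\dots,P_a$ be distinct closed points of $Y$, and let $I_i\subset\cO_{P_i}$ be ideals of finite colength. Let $J\ge1$ be an integer and put $h=\sum_i(\dim_{\Fq}\cO_{P_i}/I_i+J\deg P_i)$. If $h^2\le n$ then
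$$\Big|\Prob\Big(\bigcap_iE(I_i)\Big)-\prod_i\mu(I_i)\Big|\le C_0^{\,a}\big(q^{-J^2/2}+q^{h^2-n}\big),$$
where $C_0$ is an absolute constant. In particular, for fixed $P_i$ and $I_i$ the probability tends to $\prod_i\mu(I_i)$.
\end{proposition}
\begin{proof}
We first consider one point $P$ and one ideal $I$. Put
$$a_j=(-1)^j\prod_{i=1}^j(Q^i-1)^{-1},\qquad S_j(c)=\prod_{i=0}^{j-1}(Q^c-Q^i).$$
Then $a_jS_j(c)=(-1)^jQ^{\binom j2}\qbin cj$, where $\qbin cj$ is the Gaussian binomial coefficient in $Q$. For $c\ge1$, the rule $\qbin cj=\qbin{c-1}{j-1}+Q^j\qbin{c-1}j$ gives
$$\sum_{j<J}a_jS_j(c)=(-1)^{J-1}Q^{\binom J2}\qbin{c-1}{J-1}.$$
Hence, for all $c\ge0$,
\begin{equation}\label{E:trunc}
\Big|\one_{c=0}-\sum_{j<J}a_jS_j(c)\Big|\le|a_J|S_J(c).
\end{equation}

Let $T_j=\cO_P/I\oplus\kappa(P)^j$. If $I=\cO_P$ then $\Sur(F,T_j)=S_j(c(P))$, and we put $b_j=a_j$. If $I\subset\fm_P$ we put $b_j=a_jQ^{-j}/|(\cO_P/I)^\times|$. In this case $\Sur(F,T_j)=0$ when $c(P)=0$. When $c(P)\ge1$, Nakayama's lemma gives
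$$\Sur(F,T_j)=\Sur(F,\cO_P/I)\,Q^jS_j(c(P)-1).$$
Moreover, if $c(P)=1$ then $\Sur(F,\cO_P/I)$ equals $|(\cO_P/I)^\times|$ or $0$, according as $f_M\in I$ or not. So in both cases \eqref{E:trunc} yields
\begin{equation}\label{E:trunc2}
\Big|\one_{E(I)}-\sum_{j<J}b_j\Sur(F,T_j)\Big|\le|b_J|\Sur(F,T_J).
\end{equation}
We have $|b_j|\le4q^{-j(j+1)/2}$. Euler's identity $\sum_ja_jz^j=\prod_{i\ge1}(1-zQ^{-i})$, at $z=1$ and at $z=Q^{-1}$, shows that $\sum_{j\ge0}b_j=\mu(I)$.

For the point $P_i$, write \eqref{E:trunc2} as $|X_i-X_i'|\le t_i$, and let $b_{ij}$ be its coefficients. As $0\le X_i\le1$,
$$\Big|\prod_iX_i-\prod_iX'_i\Big|\le\prod_i(1+t_i)-1 .$$
The function $\Sur(F,-)$ is multiplicative on sheaves with disjoint supports. All the sheaves which appear on expanding these products have degree at most $h$. By Proposition~\ref{P:mom}, the expectation of the right hand side is at most $2\cdot5^aq^{-J^2/2}$, and
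$$\Big|\bE\prod_iX_i'-\prod_i\sum_{j<J}b_{ij}\Big|\le8^aq^{h^2-n}.$$
Finally, $\sum_{j<J}b_{ij}$ differs from $\mu(I_i)$ by at most $8q^{-J^2/2}$, and both have absolute value at most $8$. This proves the estimate. For the last assertion, let $n\to\infty$ and then $J\to\infty$.
\end{proof}

\section{Degeneracy schemes and the comparison theorem}\label{S:comp}

This section compares the law of $f_M$ with the uniform measure on $R_n$. Let $M'$ be the matrix formed by the first $n-1$ rows of $M$. Let $Z_M\subset Y$ be the subscheme defined by the $n$ maximal minors of $M'$. Expanding $\det M$ along its last row shows that $f_M$ vanishes on $Z_M$.

\subsection{Finiteness of the degeneracy scheme}

\begin{proposition}\label{P:finite}
There is a constant $\gamma_0>0$ such that $Z_M$ is finite with probability $1-O(e^{-\gamma_0\sqrt n})$.
\end{proposition}
\begin{proof}
We reveal the columns of $M'$ one at a time, as is usual in the study of ranks of random matrices (see e.g.\ \cite{Maples}). Put $s=n-1$, and let $N_j$ be the $s\times j$ matrix formed by the first $j$ columns, so that $M'=N_{s+1}$. Let $u_0$ be the largest integer with $(\delta+3)u_0(u_0+1)\le s/2$. Thus $u_0\gg\sqrt n$.

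We call $N_{s-u_0}$ \textit{good} if the following holds: for every non-closed point $\xi\in Y$ and every nonzero row vector $w\in\kappa(\xi)^s$ with $wN_{s-u_0}(\xi)=0$, the entries of $w$ span an $\Fq$-space of dimension greater than $u_0$.

\begin{lemma}\label{L:good}
The matrix $N_{s-u_0}$ is good with probability at least $1-u_0q^{-s/2}$.
\end{lemma}
\begin{proof}
Suppose that the entries of some $w$ as above span a space of dimension $u\le u_0$. Write $w=\omega L$, where $L$ is a $u\times s$ matrix of rank $u$ over $\Fq$, and the entries of $\omega\in\kappa(\xi)^u$ are linearly independent over $\Fq$. The columns of $LN_{s-u_0}$ lie in the kernel of
$$R_1^u\to\cO(1)\otimes\kappa(\xi),\qquad(\lambda_i)\mapsto\sum_i\omega_i\lambda_i .$$
By Lemma~\ref{L:grow} this kernel is contained in a subspace $H\subset R_1^u$ of codimension $u+1$.

Since $\dim R_1=\delta+2$, there are at most $q^{us+(\delta+2)u(u+1)}$ pairs $(L,H)$. For a fixed pair, the columns of $LN_{s-u_0}$ are independent and uniform in $R_1^u$. They all lie in $H$ with probability $q^{-(u+1)(s-u_0)}$. The product of these two numbers is at most $q^{-s+(\delta+3)u_0(u_0+1)}\le q^{-s/2}$. Now sum over $u$.
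\end{proof}

We return to the proposition. For $0\le j\le s$, let $\Sigma_j$ consist of the generic point of $Y$ together with all non-closed points $\xi$ such that $\rk N_j(\xi)<j$. We say that \textit{step $j$ fails} if there is a point $\xi\in\Sigma_j$ with
$$\rk N_{j+1}(\xi)=\rk N_j(\xi)<s .$$
If the steps before $j$ have not failed, then $N_j$ has a nonzero $j\times j$ minor. Its divisor has degree $\delta j$, so $|\Sigma_j|\le1+\delta n$.

Fix $N_j$ and a point $\xi\in\Sigma_j$ with $\rho=\rk N_j(\xi)<s$. We bound the probability that the next column $y$ lies, at $\xi$, in the span of the previous ones.

Suppose first that $j<s-u_0$. A vector of this span is determined by $\rho$ suitable coordinates. Each of the other coordinates of $y(\xi)$ takes a prescribed value with probability at most $1/q$. So the probability is at most $q^{\rho-s}\le q^{-u_0}$.

Suppose next that $j\ge s-u_0$ and that $N_{s-u_0}$ is good. Choose $w\ne0$ with $wN_j(\xi)=0$, and let $U$ be the span of its entries. Then $wy(\xi)$ is uniform in $R_1U$, so it vanishes with probability at most $q^{-u_0}$.

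Altogether, some step fails with probability $O(n^2q^{-u_0})$. Assume that no step fails, and let $\xi$ be a non-closed point with $\rk N_s(\xi)<s$. Let $j$ be the first index with $\rk N_j(\xi)<j$, so that this rank is $j-1$. For $j\le j'\le s$ we have $\rk N_{j'}(\xi)<j'$, hence $\xi\in\Sigma_{j'}$. So each of the remaining $s+1-j$ columns raises the rank by one. Therefore $M'$ has rank $s$ at every non-closed point, and $Z_M$ is finite.
\end{proof}

\subsection{Matrices with a given degeneracy scheme}
Put $m=\delta\binom n2$.

\begin{proposition}\label{P:HB}
Let $Z\subset Y^\circ$ be a finite subscheme and let $f\in R_n$. Then $\Prob(Z_M=Z)=0$ unless $\deg Z=m$. Moreover
$$\Prob(Z_M=Z)\le q^{1-2m},\qquad\Prob(Z_M=Z,\ f_M=f)\le q^{m-r_n}\Prob(Z_M=Z).$$
\end{proposition}
\begin{proof}
Assume that $Z_M=Z$. At every point of $Y$, the ideal of maximal minors of $M'$ is the unit ideal or has depth two. By the Hilbert--Burch theorem \cite[Thm.~20.15]{Eisenbud}, the transpose of $M'$ and the signed minors then form an exact sequence
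$$0\to\cO(-n)^{n-1}\to\cO(1-n)^n\to\cI_Z\to0 .$$
Twist it by $\cO(n-1)$ and use \eqref{E:coh}. We find that the signed minors are a basis of $H^0(\cI_Z(n-1))$, and that $\deg Z=r_{n-1}-n=m$. Twisting by $\cO(n)$ instead, we find that the rows of $M'$ are a basis of the kernel of the map $R_1^n\to R_n$ defined by the signed minors.

Given $Z$, there are thus at most $q^{n^2}$ possibilities for the minors, and then at most $q^{(n-1)^2}$ possibilities for $M'$. The total number of matrices $M'$ is $q^{(\delta+2)n(n-1)}$, and the first inequality follows.

Given $M'$, the form $f_M$ is the image of the last row of $M$ under the above map $R_1^n\to R_n$. It is therefore uniform in a space of dimension $(\delta+2)n-(n-1)=r_n-m$. This gives the second inequality.
\end{proof}

\subsection{Counting finite subschemes}
Let $P\in Y^\circ$ be a closed point and put $Q=|P|$. The number $h_j(Q)$ of ideals of colength $j$ in the regular two-dimensional local ring $\cO_P$ is given by
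\begin{equation}\label{E:Lustig}
\sum_{j\ge0}h_j(Q)T^j=\prod_{i\ge1}\big(1-Q^{i-1}T^i\big)^{-1}.
\end{equation}
This formula is due to Lustig \cite{Lustig}; its geometric form is the cell decomposition of the punctual Hilbert scheme \cite{ES}. It expresses $h_j(Q)$ as the sum of $Q^{j-l(\lambda)}$ over the partitions $\lambda$ of $j$, where $l(\lambda)$ is the number of parts. In particular $h_j(Q)\le2^jQ^{j-1}$ for $j\ge1$.

For a finite subscheme $Z\subset Y^\circ$, put
$$\nu(Z)=\sum_P\operatorname{length}_{\cO_P}\cO_{Z,P}.$$
This is the number of closed points of $Z$, counted with multiplicity but without regard to their degrees.

\begin{lemma}\label{L:count}
Let $K\ge1$ be an integer, and consider the finite subschemes $Z\subset Y^\circ$ of degree $m$.
\begin{enumerate}
\item At most $4m^{48}(2/3)^Kq^{2m}$ of them satisfy $\nu(Z)>K$.
\item If $0\ne f\in R_n$, then at most $n^{6K}q^m$ of them satisfy $\nu(Z)\le K$ and lie on the curve $f=0$.
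\end{enumerate}
\end{lemma}
\begin{proof}
i) Put $z=3/2$ and $\rho=1-1/m$. Summing over finite subschemes of all degrees, \eqref{E:Lustig} gives
$$\sum_Zz^{\nu(Z)}(\rho q^{-2})^{\deg Z}=\prod_{P\in Y^\circ}\prod_{i\ge1}(1-y_{P,i})^{-1},\qquad y_{P,i}=z^i|P|^{-i-1}\rho^{i\deg P}.$$
Here $y_{P,i}\le3/8$, so $-\log(1-y_{P,i})\le2y_{P,i}$. Also $\sum_iy_{P,i}\le6|P|^{-2}\rho^{\deg P}$. By \eqref{E:points}, the logarithm of the product is at most $48\sum_e\rho^e/e=48\log m$. Since $\rho^{-m}\le4$, the claim follows.

ii) Let $Z$ be supported on $a\le K$ points, of degrees $e_1,\dots,e_a$, with lengths $j_1,\dots,j_a$. Then $\sum e_ij_i=m$ and $\sum j_i\le K$. There are at most $m^{2a}$ choices for these integers. By \eqref{E:points}, the number of $Z$ for each choice is at most
$$\prod_{i=1}^a4\delta nq^{e_i}\cdot2^{j_i}q^{e_i(j_i-1)}\le2^K(4\delta n)^aq^m .$$
The sum over $a$ is at most $(16\delta nm^2)^Kq^m$, and $16\delta nm^2\le n^6$ for large $n$.
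\end{proof}

We call a form $f\in R_n$ \textit{admissible} if it does not vanish at the singular point of $Y$. When $Y$ is smooth, every form is admissible.

\begin{theorem}\label{T:comp}
There is a constant $\gamma>0$ such that, for every set $B\subset R_n$ of admissible forms and every integer $1\le K\le\sqrt n$,
$$\Prob(f_M\in B)\ll n^{6K}\frac{|B|}{|R_n|}+n^{96}e^{-\gamma K}.$$
\end{theorem}
\begin{proof}
If $f_M\in B$ then $Z_M\subset Y^\circ$. By Proposition~\ref{P:finite} we may assume that $Z_M$ is finite, at a cost $O(e^{-\gamma_0K})$. By Proposition~\ref{P:HB}, the case $f_M=0$ then has probability at most $q^{m-r_n}\le q^{-n}$. By the same proposition and Lemma~\ref{L:count}~i), the case $\nu(Z_M)>K$ has probability $O(n^{96}(2/3)^K)$.

By Lemma~\ref{L:count}~ii), at most $|B|\,n^{6K}q^m$ values of the pair $(Z_M,f_M)$ remain. By Proposition~\ref{P:HB}, each of them has probability at most $q^{1-m}/|R_n|$.
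\end{proof}

We call a sequence of sets $B\subset R_n$ \textit{negligible} if $|B|/|R_n|=O(\exp(-n^{1/3}))$. Taking $K=\lfloor n^{1/3}/(12\log n)\rfloor$ in the theorem, we obtain the following.

\begin{corollary}\label{C:comp}
If $B$ is negligible, the probability that $f_M$ is admissible and lies in $B$ is $O(\exp(-n^{1/4}))$.
\end{corollary}

\section{Computation of the densities -- smooth curves}\label{S:smooth}

We now combine Sections~\ref{S:local} and \ref{S:comp}. We say that $f$ is \textit{singular} at a closed point $P\in Y^\circ$ if $f\in\fm_P^2$. For the rest of the paper we put
$$e_0=\lfloor\sqrt n/4\rfloor,\qquad s=p^2,\qquad k=\lfloor n/s\rfloor-2,$$
so that $e_0\le k\le n/4$.

\subsection{Uniformly random forms}
This subsection is a quantitative form of the sieve of \cite[\S2]{Poonen}; see also \cite{BK}. We include the proofs because variants are needed in Section~\ref{S:char}.

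Let $I$ be an ideal of a polynomial ring over $\Fq$. The images modulo $I$ of the polynomials of degree at most $j$ increase strictly with $j$, until they fill the quotient. This has two consequences.
\begin{enumerate}
\item[(U1)] If $W$ is a finite subscheme of a chart and $\deg W\le n$, then a uniform $f\in R_n$ vanishes on $W$ with probability $q^{-\deg W}$.
\item[(U2)] Let $\xi$ be a point of an affine space, and let $e=[\kappa(\xi):\Fq]\le\infty$. If $g$ is a uniform polynomial of degree at most $k$, then $g(\xi)^s$ takes any given value with probability at most $q^{-\min(k,e)}$.
\end{enumerate}

\begin{lemma}\label{L:sieve}
Let $\Sigma\subset\bA^N$ be an open subscheme, and let $u_1,\dots,u_{N+1}$ be random polynomials of degree at most $D$, where $D\ge1$. Put $V_i=\{u_1=\dots=u_i=0\}$. Assume that for each $i$, conditionally on $u_1,\dots,u_{i-1}$, the polynomial $u_i$ vanishes at any given generic point of $V_{i-1}\cap\Sigma$ with probability at most $\varepsilon$. Then $V_{N+1}$ meets $\Sigma$ with probability at most $(N+1)D^N\varepsilon$.
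\end{lemma}
\begin{proof}
By B\'ezout's theorem, $V_{i-1}$ has at most $D^{i-1}$ irreducible components. So, outside an event of probability at most $(N+1)D^N\varepsilon$, no $u_i$ vanishes on a component of $V_{i-1}\cap\Sigma$. In that case $\dim(V_i\cap\Sigma)\le N-i$ for $i\le N$, and $V_{N+1}\cap\Sigma$ is empty.
\end{proof}

\begin{lemma}\label{L:high}
The forms $f\in R_n$ which are singular at some point of $Y^\circ$ of degree greater than $e_0$ form a negligible set.
\end{lemma}
\begin{proof}
We work in one chart, with coordinates $t,x$. By (U1), the points of degree $e$ with $e_0<e\le k$ contribute at most $\sum_{e>e_0}q^{2e}q^{-3e}\ll q^{-e_0}$.

Let $\Sigma$ be the complement of the closed points of degree at most $k$. A uniform element of $R_n$ may be written as
$$f=f_0+g_1^st+g_2^sx+g_3^s,$$
where $f_0\in R_n$ and the polynomials $g_i$ of degree at most $k$ are uniform and independent. Put $(u_1,u_2,u_3)=(\partial_tf,\partial_xf,f)$. Then $u_i-g_i^s$ depends only on $f_0,g_1,\dots,g_{i-1}$. By (U2) and Lemma~\ref{L:sieve}, the $u_i$ have a common zero in $\Sigma$ with probability $O(n^2q^{-k})$.
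\end{proof}

\subsection{Determinantal curves}
Theorem~\ref{T:A} is the case $U=Y=\bP^2$, $V=\emptyset$ of the next result. Here the implied constant may also depend on $V$.

\begin{theorem}\label{T:smooth}
Let $V$ be a finite set of closed points which contains $Y\setminus Y^\circ$, and let $U\subset Y\setminus V$ be open. The probability that $f_M$ vanishes at no point of $V$ and is singular at no point of $U$ equals
$$\prod_{P\in V}\eta(|P|)\cdot\zeta_U(4)^{-1}\prod_{i\ge3}\zeta_U(i)^{-1}+O\big(q^{-n^{1/7}}\big).$$
\end{theorem}
\begin{proof}
Put $r=\lfloor n^{1/7}\rfloor$. Let $G$ be the event that $f_M$ vanishes at no point of $V$; on $G$ the form $f_M$ is admissible. By Lemma~\ref{L:high} and Corollary~\ref{C:comp}, we may ignore the points of degree greater than $e_0$.

If $\deg P\le e_0$, then $f_M$ is singular at $P$ with probability $O(|P|^{-3})$, by Corollary~\ref{C:medium}. By \eqref{E:points}, we may therefore also ignore the points with $r<\deg P\le e_0$, at a cost $O(q^{-r})$.

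It remains to treat the set $U_r$ of closed points of $U$ of degree at most $r$. The indicator of the event that $f_M$ is singular at $P$ is
$$X_P=1-\one_{E(\cO_P)}-\one_{E(\fm_P)}+\one_{E(\fm_P^2)} .$$
Put $\theta_P=1-\mu(\cO_P)-\mu(\fm_P)+\mu(\fm_P^2)$. With $Q=|P|$ we find
\begin{equation}\label{E:factor}
1-\theta_P=\eta(Q)\Big(1+\frac{Q^{-1}-Q^{-3}}{(1-Q^{-1})^2}\Big)=(1-Q^{-4})\prod_{i\ge3}(1-Q^{-i}).
\end{equation}
In particular $0\le\theta_P\le1$ and $\theta_P\ll|P|^{-3}$, so $\sum_P\theta_P$ converges.

For $S\subset U_r$, write $X_S=\prod_{P\in S}X_P$ and $\theta_S=\prod_{P\in S}\theta_P$. Let $|S|\le r$. Expand $\one_GX_S$ into at most $4^r$ terms, and apply Proposition~\ref{P:local} to each of them with $J=4r$. We have $h=O(r^3)$, so $h^2\le n/2$. Hence
$$\bE(\one_GX_S)=\prod_{P\in V}\eta(|P|)\cdot\theta_S+O\big(q^{O(r)-8r^2}\big).$$
There are at most $q^{2r^2+O(r)}$ such sets $S$, so the sum of all these errors is $O(q^{-r})$.

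The Bonferroni inequalities give
$$\Big|\prod_{P\in U_r}(1-X_P)-\sum_{|S|<r}(-1)^{|S|}X_S\Big|\le\sum_{|S|=r}X_S,$$
and the same inequality holds with $\theta$ in place of $X$. Moreover
$$\sum_{|S|=r}\theta_S\le\frac1{r!}\Big(\sum_P\theta_P\Big)^r\ll q^{-r}.$$
It follows that
$$\bE\Big(\one_G\prod_{P\in U_r}(1-X_P)\Big)=\prod_{P\in V}\eta(|P|)\prod_{P\in U_r}(1-\theta_P)+O(q^{-r}).$$
Extending the last product to all closed points of $U$ changes it by $O(q^{-r})$. The theorem now follows from \eqref{E:factor}.
\end{proof}

A \textit{determinantal representation} of a plane curve of degree $n$ is a $\GL_n(\Fq)\times\GL_n(\Fq)$-orbit of matrices of linear forms whose determinants define the curve.

\begin{corollary}\label{C:average}
Let $g=\binom{n-1}2$. As $n\to\infty$, the average number of determinantal representations of a smooth plane curve of degree $n$ over $\Fq$ is asymptotic to
$$(1-q^{-4})\prod_{i\ge3}(1-q^{-i})\cdot q^g .$$
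\end{corollary}
\begin{proof}
If $C$ is smooth then $F$ is a line bundle on $C$, and $H^0(F)=\Fq^n$. The stabilizer of $M$ embeds in $\Aut F=\Fq^\times$, so it consists of the scalars. Let $\sigma$ be the limit in Theorem~\ref{T:A}. The total number of representations of smooth curves is then asymptotic to $\sigma(q-1)q^{n^2}/\eta(q)^2$.

By \cite[Thm.~1.1]{Poonen}, the number of smooth curves is asymptotic to $\zeta_{\bP^2}(3)^{-1}q^{r_n}/(q-1)$. Since $n^2-r_n=g-2$, the ratio is asymptotic to $\sigma\,\zeta_{\bP^2}(3)(1-q^{-1})^2\eta(q)^{-2}q^g$. This simplifies to the stated expression.
\end{proof}

\section{Computation of the densities -- characteristic polynomials}\label{S:char}

To prove Theorem~\ref{T:B} we take $\Delta=\Delta_{0,d}$. Let $\bA^2$ be the chart at the vertex $(0,0)$, with coordinates $t,x$. Then $R_n$ is spanned by the monomials $t^ix^j$ with $i+dj\le dn$. Let $v\in Y$ be the point attached to the vertex $(0,1)$. It is the only possible singular point of $Y$, and $f(v)\ne0$ exactly when $x^n$ occurs in $f$.

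We may write $M=xM_1-M_0$, where $M_1$ is constant and $M_0$ has entries of degree at most $d$ in $t$. The event $E(\cO_v)$ means that $M_1$ is invertible. Its probability exceeds $1/4$ and tends to $\eta(q)$. Conditionally on this event, the matrix $A=M_1^{-1}M_0$ is distributed as in Theorem~\ref{T:B}, and $f_M=\det(M_1)\chi_A$.

In particular, let $B$ be a negligible set of monic polynomials. Its nonzero scalar multiples again form a negligible set, so $\Prob(\chi_A\in B)\to0$ by Corollary~\ref{C:comp}.

\subsection{Defects}
Let $P\in\bA^2$ be a closed point lying over the prime $\pi$ of $\Fq[t]$. The ideals
$$\fa_P=(\pi)+\fm_P^2,\qquad\fb_P=(\pi)+\fm_P^3$$
of $\cO_P$ have colength $2$ and $3$. We call $P$ a \textit{critical point} of $f$ if $f\in\fa_P$, that is, if $P$ is a multiple zero of $f\bmod\pi$.

A \textit{defect} of $f$ is a subscheme on which $f$ vanishes and which is defined by one of the following:
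\begin{enumerate}
\item[(a)] the ideal $\fm_P^2$;
\item[(b)] the ideal $\fb_P$;
\item[(c)] the ideal $\fa_P$, where $\deg P>\deg\pi$;
\item[(d)] two ideals $\fa_P,\fa_{P'}$, where $P\ne P'$ lie over the same $\pi$ and $\deg P=\deg P'=\deg\pi$.
\end{enumerate}
We call $e=\deg P$ the \textit{level} of such a subscheme. The four types have degrees $3e,3e,2e,4e$. At level $e$ there are at most $q^{2e},q^{2e},2q^{3e/2},q^{3e}$ of them respectively. Hence
\begin{equation}\label{E:defects}
\sum_{W\text{ of level }e}q^{-\deg W}\ll q^{-e/2}.
\end{equation}

Let $f$ be monic of degree $n$ in $x$, and let $t_0\in\Fbar$ be a root of $\pi$. Then $f$ has no defect over $\pi$ if and only if $f(t_0,x)$ has at least $n-1$ distinct roots and the curve $f=0$ is smooth at all its points with $t=t_0$.

\begin{proposition}\label{P:defects}
For every $r\ge1$,
$$\limsup_{n\to\infty}\Prob(\chi_A\text{ has a defect of level}>r)\ll q^{-r/2}.$$
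\end{proposition}
\begin{proof}
By Corollary~\ref{C:medium} and \eqref{E:defects}, the levels $e$ with $r<e\le e_0$ contribute $O(q^{-r/2})$. By Corollary~\ref{C:comp}, it remains to show that the forms $f\in R_n$ with a defect of level greater than $e_0$ form a negligible set. By (U1) and \eqref{E:defects}, the levels up to $k$ account for a proportion $O(q^{-e_0/2})$.

For the levels above $k$ we use Lemma~\ref{L:sieve}. Type (a) is covered by Lemma~\ref{L:high}, and we keep the notation $\Sigma,f_0,g_i$ of its proof.

For type (b), write $f=f_0+g_1^sx^2+g_2^sx+g_3^s$. Let $D_1,D_2$ be the first two Hasse derivatives in $x$. They commute with multiplication by $s$-th powers, because $s\ge4$. A defect of type (b) gives a common zero of $(u_1,u_2,u_3)=(D_2f,D_1f,f)$. Again $u_i-g_i^s$ depends only on $f_0,g_1,\dots,g_{i-1}$. So the probability is $O(n^2q^{-k})$.

Next consider types (c) and (d) over a fixed prime $\pi$ of degree at most $k/2$. Write $f=f_0+g_2^sx+g_3^s$ and take $(u_1,u_2,u_3)=(\pi,\partial_xf,f)$. These have a common zero in $\Sigma$ with probability $O(n^2q^{-k})$. The sum over $\pi$ is $O(n^2q^{-k/2})$.

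Finally, consider types (c) and (d) with $\deg\pi>k/2$. Such a defect gives two distinct geometric critical points $(t,x)$ and $(t,x')$. Let $\Sigma'\subset\bA^3$ be the open set where $x\ne x'$ and where no prime of $\Fq[t]$ of degree at most $k/2$ vanishes. Write
$$f=f_0+w_1^sx^{s+1}+w_2^sx+w_3^sx^s+w_4^s,$$
where the $w_i\in\Fq[t]$ are independent and uniform of degree at most $k$. This form lies in $R_n$, since $sk+s+1\le n$. Put
\begin{align*}
u_1&=\partial_xf(t,x)-\partial_xf(t,x'), & u_2&=\partial_xf(t,x),\\
u_3&=f(t,x)-f(t,x'), & u_4&=f(t,x).
\end{align*}
Up to terms depending only on $f_0,w_1,\dots,w_{i-1}$, the polynomial $u_i$ equals $w_i^s(x-x')^s$ for odd $i$, and $w_i^s$ for even $i$. We apply (U2) to the image in the $t$-line of a point of $\Sigma'$. This shows that Lemma~\ref{L:sieve} applies with $\varepsilon=q^{-k/2}$. So the probability is $O(n^3q^{-k/2})$.
\end{proof}

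We also need two local probabilities. Let $Q=|P|$. The event that $P$ is not critical is the disjoint union of $E(\cO_P)$ and $E(\fm_P)\setminus E(\fa_P)$. By Proposition~\ref{P:local}, its limiting probability is
$$\alpha(Q)=\eta(Q)\Big(1+\frac{Q^{-1}-Q^{-2}}{(1-Q^{-1})^2}\Big)=\prod_{i\ge2}(1-Q^{-i}).$$
The event that $P$ is critical, but carries no defect of type (a) or (b), is $E(\fa_P)\setminus(E(\fm_P^2)\cup E(\fb_P))$. The ideal $\fm_P^2\cap\fb_P$ has colength $4$, so the limiting probability of this event is
$$\beta(Q)=\eta(Q)\,\frac{Q^{-2}-2Q^{-3}+Q^{-4}}{(1-Q^{-1})^2}=Q^{-2}\eta(Q).$$
By the same proposition, such events at finitely many distinct points are asymptotically independent of each other and of $E(\cO_v)$. The same limits therefore hold for $\chi_A$.

\subsection{The discriminant}
We prove Theorem~\ref{T:B}~iii). Let $q$ be odd and let $f$ be monic. The order of the discriminant of $f$ at $t_0\in\Fbar$ is the sum of the intersection numbers of $f$ and $\partial_xf$ at the points with $t=t_0$. At a common zero, this number is $1$ if and only if $\partial_tf\cdot\partial_x^2f\ne0$. Hence the discriminant is squarefree if and only if $f$ has no defect.

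Fix $r$. For each prime $\pi$ of degree at most $r$, consider the points of degree at most $r$ over $\pi$. There is no defect of level at most $r$ if and only if, for each such $\pi$, one of two things happens. Either none of these points is critical, or exactly one is critical, it has degree $\deg\pi$, and it carries no defect of type (a) or (b).

There are $|\pi|$ points of degree $\deg\pi$ over $\pi$, and $Q\beta(Q)/\alpha(Q)=Q^{-1}-Q^{-2}$. So the probability that $\chi_A$ has no defect of level at most $r$ tends to
$$\prod_{\deg\pi\le r}\Big(\big(1+|\pi|^{-1}-|\pi|^{-2}\big)\prod_{P\mid\pi,\ \deg P\le r}\alpha(|P|)\Big).$$
Dropping the condition $\deg P\le r$ changes this number by $O(q^{-r/2})$. Indeed $\alpha(Q)=1-O(Q^{-2})$, and the added points satisfy $\deg P>r\ge\deg\pi$, so that \eqref{E:defects} applies to them.

The fibre over $\pi$ is an affine line over a field with $|\pi|$ elements. Therefore
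$$\prod_{P\mid\pi}\alpha(|P|)=\prod_{i\ge2}(1-|\pi|^{1-i})=\eta(|\pi|).$$
We now let $r\to\infty$ and use Proposition~\ref{P:defects}. This gives the product in Theorem~\ref{T:B}~iii). Its factors are positive and equal to $1+O(|\pi|^{-2})$, so it converges to a positive number.

\subsection{The Galois group}
We prove Theorem~\ref{T:B}~i) and ii). The monic elements of $R_n$ are the polynomials $f=x^n+\sum_{i=1}^na_i(t)x^{n-i}$ with $\deg a_i\le di$.

\begin{lemma}\label{L:primitive}
Outside a negligible set, a monic $f\in R_n$ is irreducible and separable over $\Fq(t)$, and its Galois group is primitive.
\end{lemma}
\begin{proof}
The weighted degree with $\deg t=1$ and $\deg x=d$ is additive. So a monic factor of $f$ of degree $j$ in $x$ lies in $R_j$. There are $q^{d\binom{j+1}2+j}$ monic elements in $R_j$. The proportion of reducible $f$ is thus at most $\sum_{0<j<n}q^{-dj(n-j)}\le nq^{1-n}$.

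Put $e=\lceil\log_qn\rceil$ and $L=\lceil\sqrt n\rceil$. Choose $L$ distinct primes $\pi$ of degree $e$, and condition on the coefficients $a_i$ with $i\le Le$. By the Chinese remainder theorem, the $L$ reductions $f\bmod\pi$ are then independent. In each of them the last $n-Le\ge3n/4$ coefficients are uniform.

Hence $f\bmod\pi$ is divisible by a given monic irreducible polynomial of degree $\ell\le3n/4$ with probability $|\pi|^{-\ell}$. For degrees $\ell>n/2$ these events are disjoint, and there are at least $|\pi|^\ell/(2\ell)$ such polynomials of degree $\ell$. So $f\bmod\pi$ has an irreducible factor of prime degree $\ell\in(n/2,3n/4]$ with probability at least $\sum_\ell1/(2\ell)\gg1/\log n$. The probability that this fails for all $L$ primes is $O(\exp(-n^{1/3}))$.

Suppose that $f$ is irreducible and has such a factor modulo $\pi$. This factor is simple, so $f$ is not a polynomial in $x^p$, and $f$ is separable. By Hensel's lemma, $f$ has an irreducible factor of degree $\ell$ over the completion of $\Fq(t)$ at $\pi$. So $\ell$ divides the order of the Galois group, which therefore contains an $\ell$-cycle. A transitive subgroup of $\mathfrak S_n$ which contains a cycle of prime length greater than $n/2$ is primitive.
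\end{proof}

By Corollary~\ref{C:comp}, the conclusion of Lemma~\ref{L:primitive} holds for $\chi_A$ with probability tending to $1$. It remains to find a transposition.

Fix $r<r'$. The probability that $\chi_A$ has no critical point $P$ with $r<\deg P\le r'$ tends to the product of $\alpha(|P|)$ over these points. This product tends to $0$ as $r'\to\infty$, because $\sum_{P\in\bA^2}|P|^{-2}$ diverges. We combine this with Proposition~\ref{P:defects}. With probability at least $1-O(q^{-r/2})-o(1)$, the polynomial $\chi_A$ has a critical point $P$ of degree greater than $r$, and it has no defect of level greater than $r$.

In that case the prime $\pi$ below $P$ has degree $\deg P>r$, since otherwise $P$ would give a defect of type (c). All points over $\pi$ then have degree greater than $r$, so there is no defect over $\pi$. Let $t_0$ be a root of $\pi$. Over $\Fbar[[t-t_0]]$, the polynomial $\chi_A$ is the product of $n-2$ linear factors and one quadratic factor, which is Eisenstein after a translation of $x$. When $\chi_A$ is separable, its Galois group over $\Fbar(t)$ therefore contains a transposition.

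A primitive subgroup of $\mathfrak S_n$ which contains a transposition is $\mathfrak S_n$. The Galois group over $\Fbar(t)$ is then a normal subgroup of $\mathfrak S_n$ containing a transposition, so it is $\mathfrak S_n$ as well. Letting $r\to\infty$ proves i).

Finally, when $\chi_A$ is irreducible, the ring $\Fq[t][x]/(\chi_A)$ is a Dedekind domain if and only if $\chi_A$ is singular at no point of $\bA^2$. We apply Theorem~\ref{T:smooth} with $V=\{v\}$ and $U=\bA^2$, and divide by the probability of $E(\cO_v)$. Since $\zeta_{\bA^2}(i)^{-1}=1-q^{2-i}$, this gives ii) and completes the proof of Theorem~\ref{T:B}.

\end{document}
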